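\documentclass[11pt]{article}
\usepackage{amsmath,amsthm,amssymb,hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{define}[thm]{Definition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\F}{\mathbb{F}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\tr}{\mathsf{tr}}
\newcommand{\eps}{\epsilon}
\newcommand{\ip}[2]{\langle #1,#2 \rangle}

\begin{document}

\title{Superpolynomial lower bounds for locally decodable codes in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that linear locally decodable codes with a constant number of queries cannot have polynomial length over the reals, the complex numbers, or any other field of characteristic zero. A $q$-query code of dimension $k$ must have length $\exp(\Omega((\log k)^{q/(q-1)}/\log\log k))$. For every $q\geq 3$ the previous lower bounds were polynomial in $k$. The same bound holds for locally correctable codes, for approximate codes, and for non-linear codes given by rational functions. The proof adapts the method of scaling and diagonal dominance that Dvir, Saraf and Wigderson used to bound the rank of design matrices.
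\end{abstract}

\section{Introduction}

A Locally Decodable Code (LDC) encodes $k$ symbols by $n$ symbols so that each message symbol can be recovered from just $q$ positions of the encoding, even after a constant fraction of the positions has been corrupted. These codes were defined by Katz and Trevisan \cite{KT00}, and one question has been central ever since: \emph{Is there a constant $q$ for which $q$-query codes of length polynomial in $k$ exist?} Two queries force exponential length \cite{GKST06,KW04,DS07}. For three or more queries, to the best of our knowledge, all previous lower bounds are polynomial. This is so even for linear codes, whichever field one chooses.

A linear code is a list of vectors, and local decodability says that the list has many short linear dependencies. Over $\R$ and $\CC$ this places the question next to the Sylvester-Gallai theorem. Barak, Dvir, Wigderson and Yehudayoff \cite{BDWY11} developed this connection by introducing design matrices, and Dvir, Saraf and Wigderson \cite{DSW14} gave nearly optimal bounds on their rank. Their method has two parts. One first rescales the matrix so that its $\ell_2$ norms are balanced. One then bounds the sum of squares of the inner products between columns, which shows that the Gram matrix is diagonal dominant. This requires every two columns to meet in few rows. For three or more queries nothing in the definition of a code guarantees that. We show how to do without this hypothesis, and so answer the question above in the negative for linear codes in characteristic zero.

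\subsection{Length of locally decodable codes}

We use the standard combinatorial definition of a linear LDC. The vectors $v_1,\ldots,v_n$ below are the linear forms that compute the symbols of the encoding, and $e_1,\ldots,e_k$ is the standard basis.

\begin{define}[Linear LDC]\label{def-ldc}
Let $\F$ be a field and let $\delta>0$. A list $v_1,\ldots,v_n\in\F^k$ is a \emph{$(q,\delta)$-LDC} if for each $i\in[k]$ there are at least $\delta n$ pairwise disjoint sets $B\subseteq[n]$, each of size at most $q$, such that $e_i$ lies in the span of $\{v_x : x\in B\}$.
\end{define}

Any linear code in which every message symbol can be recovered from $q$ surviving positions, whenever at most $\delta n$ positions are erased, is a $(q,\delta/q)$-LDC. To see this, take a maximal disjoint family of recovering sets. The following bounds were known for linear codes over arbitrary fields, and we know of no better exponents over $\R$ or $\CC$.

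\begin{thm}[\cite{KT00,DS07,Woo12}]\label{thm-old}
Fix $q\geq 2$ and $\delta>0$. Over any field, a $(q,\delta)$-LDC satisfies $n=\Omega(k^{q/(q-1)})$. If $q=3$ then $n=\Omega(k^2)$, and if $q=2$ then $n=2^{\Omega(k)}$.
\end{thm}

Our main result is a superpolynomial bound for every $q$.

\begin{thm}\label{thm-ldc}
For every $q\geq 2$ there is a constant $C_q$ such that each $(q,\delta)$-LDC of length $n\geq 16$ over a field of characteristic zero satisfies
$$\delta k\leq \exp\left(C_q\,(\ln n\cdot\ln\ln n)^{1-1/q}\right).$$
In particular, for fixed $q$ and $\delta$,
$$n\geq \exp\left(\Omega\left(\frac{(\ln k)^{q/(q-1)}}{\ln\ln k}\right)\right).$$
\end{thm}

An exponential bound is false in general. The matching vector codes of Efremenko \cite{Efr12}, which build on the work of Yekhanin \cite{Yek08}, can be defined over $\CC$, and with four queries they have length $\exp(\exp(O(\sqrt{\log k\log\log k})))$. We do not close the gap between this and Theorem~\ref{thm-ldc}. Our proof also says nothing about codes over a fixed finite field.

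\paragraph{Related work:} For binary codes the best general lower bound that we know of is $k^{q/(q-2)}$, up to logarithmic factors. It is due to Kerenidis and de Wolf \cite{KW04} for even $q$, to Alrabiah, Guruswami, Kothari and Manohar \cite{AGKM23} for $q=3$, and to \cite{BHKL25,JM25} for larger odd $q$. These bounds deteriorate as the alphabet grows and do not apply to infinite fields. The work closest to ours in method is \cite{DSW17}, discussed below. It puts the vectors of a three-query code in isotropic position, using the theorem of Barthe and Forster \cite{Bar98,For02}, and deduces that the decoding triples are clustered. Dvir and Hu \cite{DH16} used such a scaling for subspaces. Our way of finding clusters is a variant of an argument of Arora, Barak and Steurer \cite{ABS15}.

\subsection{Configurations with many dependent tuples}

In a Locally Correctable Code (LCC) all symbols of the encoding can be recovered locally. Geometrically, this generalizes the Sylvester-Gallai condition from collinear triples to larger dependent sets.

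\begin{define}[Linear LCC]
A list of vectors $v_1,\ldots,v_n$ is a \emph{$(q,\delta)$-LCC} if for each $i\in[n]$ there are at least $\delta n$ pairwise disjoint sets $B\subseteq[n]$, each of size at most $q$, such that $v_i$ lies in the span of $\{v_x:x\in B\}$. Its \emph{dimension} is the dimension of the span of the list.
\end{define}

Over $\CC$, two-query LCCs have dimension bounded in terms of $\delta$ \cite{BDWY11}. For three queries the following improvement on Theorem~\ref{thm-old} was known.

\begin{thm}[\cite{DSW17}]
There is an absolute constant $c>0$ such that, for fixed $\delta$, every $(3,\delta)$-LCC over $\R$ has dimension $O(n^{1/2-c})$.
\end{thm}

Kothari and Manohar \cite{KM24} proved a polylogarithmic bound on the dimension of linear three-query LCCs over a fixed finite field. Their bound depends on the size of the field, and we know of no bound $n^{o(1)}$ for four queries over any field. Theorem~\ref{thm-ldc} gives one for every constant number of queries.

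\begin{cor}\label{cor-lcc}
A $(q,\delta)$-LCC of length $n\geq 16$ over a field of characteristic zero has dimension at most $\delta^{-1}\exp\left(C_q(\ln n\cdot\ln\ln n)^{1-1/q}\right)$.
\end{cor}

\subsection{Approximate decoding and large symbols}

Our argument needs much less than exact decoding, and it allows each position to hold several field elements.

\begin{define}[Approximate LDC]
Let $\alpha,\delta>0$ and $w\geq 1$. A list of subspaces $V_1,\ldots,V_n\subseteq\CC^k$, each of dimension at most $w$, is a \emph{$(q,\alpha,\delta)$-approximate LDC of width $w$} if for each $i\in[k]$ there are at least $\delta n$ pairwise disjoint sets $B\subseteq[n]$, each of size at most $q$, such that the orthogonal projection of $e_i$ to $\sum_{x\in B}V_x$ has norm at least $\alpha$.
\end{define}

Real codes of this kind with $w=1$ were introduced by Bri\"et, Dvir, Hu and Saraf \cite{BDHS14}. For fixed $\alpha$ and $\delta$ they proved $n=2^{\Omega(\sqrt k)}$ when $q=2$, and $n=\Omega(k^{q/(q-1)})$ in general. All of our results follow from the next theorem.

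\begin{thm}\label{thm-main}
For every $q\geq 2$ there is a constant $C'_q$ such that each $(q,\alpha,\delta)$-approximate LDC of width $w$ with $N=nk\geq 16$ satisfies
$$\alpha^2\delta k\leq\exp\left(C'_q\,(\ln N\cdot\ln\ln N)^{1-1/q}\,(\ln 2w)^{1/q}\right).$$
\end{thm}

Thus, for fixed $q,\alpha,\delta$, a code of polynomial length must have width $k^{\Omega(1/(\log\log k)^{q-1})}$.

\subsection{Non-linear codes}

In characteristic zero an algebraic encoding can be linearized by taking derivatives. This gives the following extension.

\begin{cor}\label{cor-rational}
Let $\F$ have characteristic zero and let $f_1,\ldots,f_n\in\F(X_1,\ldots,X_k)$, with $n\geq 16$. Suppose that for each $i\in[k]$ there are at least $\delta n$ pairwise disjoint sets $B\subseteq[n]$, each of size at most $q$, such that $X_i$ is algebraic over $\F(f_x:x\in B)$. Then the bounds of Theorem~\ref{thm-ldc} hold.
\end{cor}

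\subsection{Organization}

Section~\ref{sec:prelim} contains two spectral lemmas. Theorem~\ref{thm-main} is proved in Section~\ref{sec:main}. In Section~\ref{sec:apps} we deduce Theorem~\ref{thm-ldc} and the two corollaries. The proofs do not depend on any of the results quoted above.

\section{Preliminaries -- Correlation and clusters}\label{sec:prelim}

For Hermitian matrices, $A\preceq A'$ means that $A'-A$ is positive semidefinite (PSD). We write $\|A\|_F$ for the Frobenius norm, and we often use that $\tr(AA')\geq0$ when $A$ and $A'$ are PSD.

Let $G$ be a non-empty finite set with the uniform probability measure, and let $\cP,\cP'$ be two partitions of $G$. A function on $G$ is \emph{$\cP$-measurable} if it is constant on each part of $\cP$. We write $\E_{\cP}$ for the operator that averages a function over each part of $\cP$. On the space of real $\cP$-measurable functions, with inner product $\ip{f}{g}=\E[fg]$, define
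$$M=\E_{\cP}\E_{\cP'}.$$
This operator is self-adjoint, and $\ip{f}{Mf}=\E[(\E_{\cP'}f)^2]$. Hence its eigenvalues lie in $[0,1]$. It also preserves non-negativity and averages.

The first lemma considers two matrix-valued functions that are correlated, although one of them is small on average in every direction. This forces $M$ to have many large eigenvalues.

\begin{lem}\label{lem:trace}
Let $A$ be a $\cP$-measurable and $A'$ a $\cP'$-measurable function on $G$, whose values are matrices with $0\preceq A,A'\preceq I$ and $\tr A,\tr A'\leq W$. Suppose that $\E A\preceq\rho I$ and $\E\,\tr(AA')\geq\eta>0$. Then for every integer $t\geq1$,
$$\tr (M^t)\geq\frac{1}{\rho}\left(\frac{\eta}{W}\right)^{2t}.$$
\end{lem}
\begin{proof}
Let $\phi_l$ be an orthonormal eigenbasis of $M$, with eigenvalues $\lambda_l$, and put $a_l=\|\E[\phi_lA]\|_F^2$. By Parseval's identity, $\sum_l a_l=\E\|A\|_F^2\leq W$.

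Let $\omega,\omega'$ be independent random elements of $G$. Since $\tr(A(\omega)A(\omega'))$ is symmetric and non-negative,
\begin{align*}
a_l&=\E\left[\phi_l(\omega)\phi_l(\omega')\,\tr(A(\omega)A(\omega'))\right]\\
&\leq\E\left[\phi_l(\omega)^2\,\tr(A(\omega)A(\omega'))\right]
=\E\left[\phi_l^2\,\tr(A\cdot\E A)\right]\leq\rho W.
\end{align*}
Next, $\eta\leq\E\,\tr((\E_{\cP'}A)A')$ and $\E\|A'\|_F^2\leq W$. So Cauchy-Schwarz gives
$$\sum_l\lambda_la_l=\E\|\E_{\cP'}A\|_F^2\geq\eta^2/W.$$
By H\"older's inequality,
$$\left(\frac{\eta^2}{W}\right)^t\leq\Big(\sum_l\lambda_l^ta_l\Big)\Big(\sum_la_l\Big)^{t-1}\leq\rho W^t\,\tr(M^t).\qedhere$$
\end{proof}

The second lemma turns large eigenvalues into a small cluster. As in \cite{ABS15}, we follow a random walk until its collision probability stops dropping quickly, and then take a level set.

\begin{lem}\label{lem:cluster}
Let $N\geq\max\{|G|,16\}$, let $0<\eps\leq1$, and put $t=2\lceil 20\eps^{-1}\ln\ln N\rceil$. Suppose that $\tr(M^t)\geq b\geq 2^{20/\eps}$. Then there are a union $X$ of parts of $\cP$ and a union $X'$ of parts of $\cP'$ such that $s=|X\cap X'|/|G|$ satisfies
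$$0<s\leq b^{-1/2}\qquad\text{and}\qquad |X\cap X'|\geq s^{\eps/2}\,|X\cup X'|.$$
\end{lem}
\begin{proof}
The sequence $m_j=\tr(M^j)$ is non-increasing and $m_0\leq N$. There is an even $j<t$ with $m_{j+1}\geq m_j^{1-\eps/20}$, since otherwise
$$\ln m_t\leq(1-\eps/20)^{t/2}\ln N\leq 1.$$
Fix such a $j$, and put $m=m_j\geq b$ and $\theta=m^{-\eps/20}$.

For a part $z$ of $\cP$ of measure $p_z$, let $f_z=M^{j/2}(1_z/p_z)$. This function is non-negative and has average $1$. The functions $1_z/\sqrt{p_z}$ form an orthonormal basis, so
$$\sum_zp_z\ip{f_z}{f_z}=m,\qquad\sum_zp_z\ip{f_z}{Mf_z}=m_{j+1}\geq\theta m.$$
Hence for some $f=f_z$, with $g=\E_{\cP'}f$, we have $\E[fg]\geq\frac{\theta}{2}(\E f^2+m)$.

Let $u=\min(f,g)$ and $v=\max(f,g)$. Then $uv=fg$, $\E u\leq 1$ and $\E v^2\leq\E f^2+\E g^2\leq2\E f^2$. By Cauchy-Schwarz,
$$\E u^2\geq\frac{\theta^2(\E f^2+m)^2}{8\,\E f^2}\geq\frac{\theta^2}{8}\E f^2+h,\qquad\text{where }h=\frac{\theta^2m}{4}.$$
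Since $\max(u^2-h^2,0)\geq u^2-hu$, it follows that
$$\int_{h^2}^\infty\Pr[u^2>y]\,dy\geq\E u^2-h\geq\frac{\theta^2}{16}\E v^2\geq\frac{\theta^2}{16}\int_{h^2}^\infty\Pr[v^2>y]\,dy.$$
The left side is positive, because $\E v^2>0$. So there is $y\geq h^2$ with $\Pr[u^2>y]\geq\frac{\theta^2}{16}\Pr[v^2>y]>0$.

Take $X=\{f^2>y\}$ and $X'=\{g^2>y\}$, so that $X\cap X'=\{u^2>y\}$ and $X\cup X'=\{v^2>y\}$. By Markov's inequality and $m\geq 2^{20}$,
$$s\leq 1/h\leq4m^{-0.9}\leq m^{-0.8}\leq b^{-1/2}.$$
Finally $m^{\eps/5}\geq16$, so $\theta^2/16\geq m^{-0.3\eps}\geq s^{\eps/2}$.
\end{proof}

\section{Proof of the length bound}\label{sec:main}

This section proves Theorem~\ref{thm-main}. Fix a code as in the theorem. For each $i\in[k]$ and each of its decoding sets $B$, list the elements of $B$ as $x_1,\ldots,x_q$, with repetitions if $|B|<q$. Let $\Omega$ be the set of all the resulting tuples $\omega=(i,x_1,\ldots,x_q)$. The decoding sets of $i$ are disjoint, so
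\begin{equation}\label{eq:matching}
\text{for each $j\in[q]$, the pair $(i,x_j)$ determines $\omega$.}
\end{equation}
In particular $\delta nk\leq|\Omega|\leq N$. The letters $R,S,T,U$ will denote non-empty subsets of $[q]$. We fix $0<\eps\leq1$, to be chosen at the end, and put
$$t=2\lceil 20\eps^{-1}\ln\ln N\rceil,\qquad\tau=4^{-q-1}.$$

By \eqref{eq:matching}, a subspace of small dimension that is determined by a single query $x_j$ is nearly orthogonal to $e_i$ for most tuples. Decoding can still succeed if the queried subspaces are nearly dependent, since their sum then contains directions that are far from each of them. We remove such near-dependencies in three steps. The last two are the counterparts of the two steps in \cite{DSW14}, and the first replaces the design hypothesis made there.

\paragraph{Step 1 -- Finding a design:} We discard some tuples and give each set $S$ of queries a label that can be computed from any one query in $S$. We do this so that the labels of $S$ and $T$ have little in common beyond the label of $S\cup T$.

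\paragraph{Step 2 -- Scaling along the labels:} For each $U$ and each value of its label we shrink a few directions of $\CC^k$. This balances the directions that belong to proper subsets of $U$.

\paragraph{Step 3 -- Diagonal dominance:} For most tuples, the first two steps bound the sum of squared inner products between directions that belong to different sets. The contributions of the sets to the decoding of $e_i$ then add up, within a factor of two, and each of them is small on average.

\subsection{The design lemma}

\begin{define}[Labelling]
A \emph{labelling} consists of a non-empty set $\Omega'\subseteq\Omega$ and a partition $\cP_S$ of $\Omega'$ for each $S$, such that:
\begin{enumerate}
\item $\cP_{\{j\}}$ is the partition according to the value of $x_j$.
\item If $S\subseteq T$ then $\cP_S$ refines $\cP_T$.
\end{enumerate}
Its \emph{value} is $|\Omega'|/\prod_SN_S^{\eps}$, where $N_S$ is the size of the largest part of $\cP_S$.
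\end{define}

For the rest of the section we fix a labelling of maximum value. One possible labelling keeps all of $\Omega$ and uses a single part whenever $|S|\geq2$. Comparing with it gives
\begin{equation}\label{eq:large}
|\Omega'|\geq\delta nk\cdot N^{-\eps2^q}.
\end{equation}
We call $S$ and $T$ \emph{incomparable} if neither contains the other.

\begin{lem}\label{lem:design}
Let $S,T$ be incomparable, let $U=S\cup T$, and let $W\geq1$. Let $A$ be a $\cP_S$-measurable and $A'$ a $\cP_T$-measurable function on $\Omega'$, with $0\preceq A,A'\preceq I$ and $\tr A,\tr A'\leq W$. Suppose that the average of $A$ over each part of $\cP_U$ is at most $\rho I$, where $\rho=(\tau/W)^{8t}$. Then fewer than $\tau|\Omega'|$ tuples satisfy $\tr(AA')\geq\tau$.
\end{lem}
\begin{proof}
Call these tuples \emph{bad}, and suppose that there are at least $\tau|\Omega'|$ of them. We construct a labelling of larger value. Put $b=\tau^{-t}$, and note that $b\geq2^{20/\eps}$.

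Treat each part $G$ of $\cP_U$ as follows, starting from $G_0=G$. Suppose that $G_0$ contains at least $\frac{\tau}{2}|G|$ bad tuples. Then the average of $A$ over $G_0$ is at most $(2\rho/\tau)I$, and the average of $\tr(AA')$ is at least $\tau^2/2$. Apply Lemma~\ref{lem:trace} to $G_0$ and the restrictions of $\cP_S,\cP_T$. As $\tau\leq1/2$, it gives
$$\tr(M^t)\geq\frac{\tau}{2\rho}\left(\frac{\tau^2}{2W}\right)^{2t}\geq\tau^{2-2t}\geq b.$$
Let $X,X'\subseteq G_0$ and $s$ be given by Lemma~\ref{lem:cluster}. Record $X\cap X'$ as a \emph{cluster} with parameter $s$, delete $X\cup X'$ from $G_0$, and repeat. Stop when $G_0$ contains fewer than $\frac{\tau}{2}|G|$ bad tuples.

In total at least $\frac{\tau}{2}|\Omega'|$ tuples are deleted. No part of $\cP_S$ or of $\cP_T$ meets two clusters. Indeed, such a part lies in a single $G$, and the first time it meets a cluster all of its remaining elements are deleted.

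Every parameter lies in $[1/N,b^{-1/2}]$. This range is covered by at most $\log_2N$ intervals $(\sigma/2,\sigma]$ with $\sigma\leq b^{-1/2}$. Choose the interval whose clusters account for the most deleted tuples, and let $\Omega''$ be the union of these clusters. Then
$$|\Omega''|\geq(\sigma/2)^{\eps/2}\,\frac{\tau|\Omega'|}{2\log_2N}\geq\sigma^{\eps/2}\,\frac{\tau|\Omega'|}{4\log_2N}.$$

Restrict every partition to $\Omega''$. Then, for each $R\subseteq U$, replace $\cP_R$ by its common refinement with the partition into clusters. Condition 2 of the definition is preserved. So is Condition 1: if $j\in U$, then two tuples with the same $x_j$ lie in one part of $\cP_S$ or of $\cP_T$, and hence in one cluster.

No $N_R$ has increased, and the largest part of the new $\cP_U$ has size at most $\sigma N_U$. The value is therefore multiplied by at least
$$\frac{\sigma^{-\eps/2}\,\tau}{4\log_2N}\geq\frac{b^{\eps/4}\,\tau}{4\log_2N}\geq\frac{\tau^{1-10\ln\ln N}}{4\log_2N}\geq\frac{(\ln N)^9}{4\log_2N}>1,$$
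where we used $\ln\ln N\geq1$ and $\tau\leq1/e$. This contradicts maximality.
\end{proof}

\subsection{The scaling lemma}

Given a $k\times k$ PSD matrix $P_S$ for every $S$, define
\begin{equation}\label{eq:defs}
Q_S=I+\sum_{R\supseteq S}P_R,\qquad Q_S^-=Q_S-P_S,\qquad D_S=(Q_S^-)^{-1}-Q_S^{-1}\succeq0.
\end{equation}
For $S\subsetneq U$ define the scaled matrix
$$A_{S,U}=Q_U^{1/2}D_SQ_U^{1/2}.$$
It may help to think of a standard Gaussian message, of which each set $S$ makes a noisy linear measurement with precision $P_S$. Then $D_S$ is the drop in the covariance of the message caused by the measurement of $S$, once those of its proper supersets are known.

We let each $P_S$ be a $\cP_S$-measurable function on $\Omega'$. By Condition 2, the functions $Q_S$, $Q_S^-$, $D_S$ and $A_{S,U}$ are then $\cP_S$-measurable too. Define
$$W_1=w,\qquad\rho_r=(\tau/W_{r-1})^{8t},\qquad W_r=2^qW_{r-1}/\rho_r\qquad(2\leq r\leq q).$$
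The sequence $W_r$ is increasing and $W_r/\tau\leq(W_{r-1}/\tau)^{9t}$. Hence
\begin{equation}\label{eq:Wq}
W_q\leq(w/\tau)^{(9t)^{q-1}}.
\end{equation}
As in the usual proofs of scaling theorems (see, e.g., \cite{Bar98}), we find the scaling by optimizing a logarithmic potential.

\begin{lem}\label{lem:scaling}
Suppose that for each $j\in[q]$ we are given a $\cP_{\{j\}}$-measurable function $P_{\{j\}}$ whose values are PSD matrices of rank at most $w$. Then there are $\cP_U$-measurable PSD-valued functions $P_U$, for $|U|\geq2$, such that:
\begin{enumerate}
\item For every $S$, we have $\tr D_S\leq W_{|S|}$ on $\Omega'$.
\item For $S\subsetneq U$, we have $0\preceq A_{S,U}\preceq I$ and $\tr A_{S,U}\leq W_{|S|}$ on $\Omega'$.
\item For $S\subsetneq U$, the average of $A_{S,U}$ over each part of $\cP_U$ is at most $\rho_{|U|}I$.
\end{enumerate}
\end{lem}
\begin{proof}
Put $c_1=1$ and $c_r=\rho_rc_{r-1}$, so that $c_r$ is decreasing and $c_rW_r=2^{q(r-1)}w$. Choose the functions $P_U$, $|U|\geq2$, to minimize
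$$\Phi=\sum_{\omega\in\Omega'}\sum_Sc_{|S|}\left(\ln\det Q_S(\omega)-\ln\det Q_S^-(\omega)\right).$$
To see that the minimum is attained, note that every summand is non-negative. A bound on $\Phi$ therefore bounds every ratio $\det Q_S/\det Q_S^-$. Since $Q_S\succeq I$, downward induction on $|S|$ then bounds every $P_S$. So the sublevel sets of $\Phi$ are compact.

Fix $U$ with $|U|=r\geq2$ and a part $G$ of $\cP_U$, and write $\E_G$ for the average over $G$. The matrices $P_U$ and $Q_U$ are constant on $G$. The matrix $P_U$ occurs in $Q_S$ exactly when $S\subseteq U$, and in $Q_S^-$ exactly when $S\subsetneq U$. So if the value of $P_U$ on $G$ moves in a direction $\Delta$, the derivative of $\Phi$ is $|G|\,\tr(Z\Delta)$, where
$$Z=c_rQ_U^{-1}-\sum_{S\subsetneq U}c_{|S|}\,\E_GD_S.$$
All PSD directions are feasible, and so is $\Delta=-P_U$. Hence
$$Z\succeq0\qquad\text{and}\qquad\tr(ZP_U)=0.$$
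The first relation gives $\E_GA_{S,U}\preceq(c_r/c_{|S|})I\preceq\rho_rI$, which is the third assertion.

For the other two, put $w_S=\tr(Q_S^{-1}P_S)=\tr(D_SQ_S^-)$. We show by induction on $|S|$ that $w_S\leq W_{|S|}$ everywhere. For $|S|=1$ this holds because $P_S\preceq Q_S$ and $P_S$ has rank at most $w$. For $S\subsetneq U$ we have $P_U\preceq Q_U\preceq Q_S^-$. So the relation $\tr(ZP_U)=0$ gives, on $G$,
$$c_rw_U=\sum_{S\subsetneq U}c_{|S|}\,\E_G\,\tr(D_SP_U)\leq\sum_{S\subsetneq U}c_{|S|}W_{|S|}\leq2^q\cdot2^{q(r-2)}w=c_rW_r.$$
This completes the induction. From $I\preceq Q_S^-$ and $Q_U\preceq Q_S^-$ we get $\tr D_S\leq w_S$ and $\tr A_{S,U}\leq w_S$. Finally $D_S\preceq(Q_S^-)^{-1}\preceq Q_U^{-1}$, so $A_{S,U}\preceq I$.
\end{proof}

\subsection{The diagonal dominance lemma}

The next lemma concerns a single tuple. Its proof identifies $\tr(A_{S,U}A_{T,U})$ with the sum of squares of an off-diagonal block in a Gram matrix.

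\begin{lem}\label{lem:dominant}
Let $P_S$ be PSD matrices, with notation as in \eqref{eq:defs}. Suppose that $\tr(A_{S,S\cup T}\,A_{T,S\cup T})\leq\tau$ for all incomparable $S,T$. Then
$$I-\Big(I+\sum_SP_S\Big)^{-1}\preceq2\sum_SD_S.$$
\end{lem}
\begin{proof}
Let $\cH$ be an orthogonal direct sum of copies of $\CC^k$, one indexed by $0$ and one by each $S$. Write $h(0)$ and $h(S)$ for the components of $h\in\cH$, and let $J:\CC^k\to\cH$ be the inclusion of the copy indexed by $0$. Let $L_S\subseteq\cH$ consist of the vectors with $h(0)=P_S^{1/2}h(S)$ and with all components other than $h(0),h(S)$ equal to zero.

For a family $\cU$ of sets, let $\Pi_{\cU}$ be the orthogonal projection to $\sum_{R\in\cU}L_R$. After omitting zero rows, this subspace is the column space of $\binom{Y}{I}$, where $Y$ is the block row $(P_R^{1/2})_{R\in\cU}$. Therefore
\begin{equation}\label{eq:proj}
J^*\Pi_{\cU}J=Y(I+Y^*Y)^{-1}Y^*=I-\Big(I+\sum_{R\in\cU}P_R\Big)^{-1}.
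\end{equation}

Let $H_S$ be the orthogonal complement of $\sum_{R\supsetneq S}L_R$ inside $\sum_{R\supseteq S}L_R$, and let $E_S$ be the orthogonal projection to $H_S$. By \eqref{eq:proj},
\begin{equation}\label{eq:DS}
J^*E_SJ=D_S.
\end{equation}
Downward induction on $|S|$ shows that $\sum_SH_S=\sum_SL_S$.

We claim that for $S\neq T$, $h\in H_S$ and $h'\in H_T$,
\begin{equation}\label{eq:angle}
|\ip{h}{h'}|\leq2^{-q-1}\|h\|\,\|h'\|.
\end{equation}
If one of $S,T$ contains the other, then $H_S\perp H_T$ by definition. Otherwise let $U=S\cup T$. The only components in which both $h$ and $h'$ can be non-zero are $0$ and the sets $R\supseteq U$. Such an $R$ properly contains $S$ and $T$, so $h$ and $h'$ are orthogonal to $L_R$. This means that $h(R)=-P_R^{1/2}h(0)$ and $h'(R)=-P_R^{1/2}h'(0)$. Hence
$$\ip{h}{h'}=\ip{Q_U\,h(0)}{h'(0)}.$$
Let $(h_a)$ and $(h'_c)$ be orthonormal bases of $H_S$ and $H_T$. By \eqref{eq:DS} we have $\sum_ah_a(0)h_a(0)^*=D_S$, and likewise for $T$. So
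$$\sum_{a,c}|\ip{h_a}{h'_c}|^2=\tr(Q_UD_SQ_UD_T)=\tr(A_{S,U}A_{T,U})\leq4^{-q-1},$$
and \eqref{eq:angle} follows by Cauchy-Schwarz.

Now let $y\in\CC^k$, and let $g$ be the orthogonal projection of $Jy$ to $\sum_SL_S$. Write $g=\sum_Sg_S$ with $g_S\in H_S$. There are fewer than $2^q$ sets $S$, so \eqref{eq:angle} gives $\|g\|^2\geq\frac12\sum_S\|g_S\|^2$. Consequently
$$\|g\|^2=\ip{Jy}{g}=\sum_S\ip{E_SJy}{g_S}\leq\Big(\sum_Sy^*D_Sy\Big)^{1/2}\cdot\sqrt2\,\|g\|.$$
Thus $\|g\|^2\leq2\sum_Sy^*D_Sy$. By \eqref{eq:proj}, this is the assertion of the lemma.
\end{proof}

\subsection{Proof of Theorem~\ref{thm-main}}

Let $\pi_x$ be the orthogonal projection to $V_x$. As $\lambda\to\infty$, the matrix $I-(I+\lambda\sum_j\pi_{x_j})^{-1}$ tends to the orthogonal projection to $V_{x_1}+\dots+V_{x_q}$. Since $\Omega$ is finite, we can fix $\lambda$ so that for every tuple $(i,x_1,\ldots,x_q)\in\Omega$ the $(i,i)$ entry of this matrix is at least $\alpha^2/2$. Put $P_{\{j\}}=\lambda\pi_{x_j}$ and take the remaining $P_U$ from Lemma~\ref{lem:scaling}. None of the bounds in that lemma depends on $\lambda$.

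Let $S,T$ be incomparable, and put $U=S\cup T$ and $r=|U|$. Both $S$ and $T$ have size at most $r-1$. By Lemma~\ref{lem:scaling}, the functions $A_{S,U}$ and $A_{T,U}$ satisfy the hypotheses of Lemma~\ref{lem:design} with $W=W_{r-1}$ and $\rho=\rho_r$. So $\tr(A_{S,U}A_{T,U})<\tau$ for all but $\tau|\Omega'|$ tuples. There are fewer than $4^q$ pairs $S,T$, so at least half of the tuples in $\Omega'$ satisfy the hypothesis of Lemma~\ref{lem:dominant}. Since $\sum_SP_S\succeq\lambda\sum_j\pi_{x_j}$, each such tuple satisfies
$$\sum_S(D_S)_{ii}\geq\alpha^2/4.$$

On the other hand, fix $S$ and choose $j\in S$. The matrix $D_S$ is the same for all tuples of $\Omega'$ with a given value of $x_j$. By \eqref{eq:matching} these tuples have distinct indices $i$, so the sum of $(D_S)_{ii}$ over them is at most $\tr D_S\leq W_q$. Summing over the $n$ values of $x_j$, and then over $S$, we obtain
$$\frac{\alpha^2}{8}|\Omega'|\leq2^qnW_q.$$
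Together with \eqref{eq:large} and \eqref{eq:Wq}, this shows that for every $0<\eps\leq1$,
\begin{equation}\label{eq:final}
\ln(\alpha^2\delta k)\leq(q+3)\ln2+2^q\eps\ln N+(9t)^{q-1}\ln(4^{q+1}w).
\end{equation}

We now choose
$$\eps=\left(\frac{(\ln\ln N)^{q-1}\ln2w}{\ln N}\right)^{1/q},$$
so that
$$\eps\ln N=\left(\frac{\ln\ln N}{\eps}\right)^{q-1}\ln2w=(\ln N\cdot\ln\ln N)^{1-1/q}(\ln2w)^{1/q}.$$
If $\eps>1$ the theorem is trivial, because $\alpha^2\delta k\leq N$. Otherwise $t\leq42\eps^{-1}\ln\ln N$ and $\eps\ln N\geq\ln2$. Each of the three terms on the right of \eqref{eq:final} is then at most $\eps\ln N$ times a constant that depends only on $q$. \qed

\section{Proof of Theorem~\ref{thm-ldc} and its corollaries}\label{sec:apps}

\begin{proof}[Proof of Theorem~\ref{thm-ldc}]
The entries of $v_1,\ldots,v_n$ generate a finitely generated field of characteristic zero, and such a field embeds in $\CC$. Ranks of matrices do not change under field extensions, so we may assume that $\F=\CC$. The subspaces $V_x=\CC v_x$ form a $(q,1,\delta)$-approximate LDC of width $1$. The vectors span $\CC^k$, so $k\leq n$ and $16\leq N\leq n^2$. The first bound now follows from Theorem~\ref{thm-main}.

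For the second bound, fix $q$ and $\delta$ and let $k$ be large. If $\ln n\geq(\ln k)^2$ there is nothing to prove. Otherwise $\ln\ln n\leq2\ln\ln k$, and the first bound gives $(\ln k)^{q/(q-1)}=O(\ln n\cdot\ln\ln k)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-lcc}]
Choose a basis of the span from among the vectors of the list, and write all the vectors in this basis. The result is a $(q,\delta)$-LDC in which $k$ is the dimension of the LCC.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor-rational}]
Let $K=\F(X_1,\ldots,X_k)$ and let $v_x=\nabla f_x\in K^k$. Suppose that $X_i$ is algebraic over $K_B=\F(f_x:x\in B)$, with minimal polynomial $p(Y)=\sum_la_lY^l$. Differentiating $p(X_i)=0$ gives
$$p'(X_i)\,e_i=-\sum_lX_i^l\,\nabla a_l.$$
Each $a_l$ belongs to $K_B$, so $\nabla a_l$ lies in the $K$-span of $\{v_x:x\in B\}$. In characteristic zero $p'(X_i)\neq0$, so $e_i$ lies in this span as well. Thus $v_1,\ldots,v_n$ is a $(q,\delta)$-LDC over $K$, and Theorem~\ref{thm-ldc} applies.
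\end{proof}

\begin{thebibliography}{BDWY11}

\bibitem[ABS15]{ABS15}
S.~Arora, B.~Barak, and D.~Steurer.
Subexponential algorithms for unique games and related problems.
\emph{J. ACM}, 62(5), 2015.

\bibitem[AGKM23]{AGKM23}
O.~Alrabiah, V.~Guruswami, P.~K. Kothari, and P.~Manohar.
A near-cubic lower bound for 3-query locally decodable codes from semirandom CSP refutation.
In \emph{Proc. STOC}, 2023.

\bibitem[Bar98]{Bar98}
F.~Barthe.
On a reverse form of the Brascamp-Lieb inequality.
\emph{Invent. Math.}, 134:335--361, 1998.

\bibitem[BDHS14]{BDHS14}
J.~Bri\"et, Z.~Dvir, G.~Hu, and S.~Saraf.
Lower bounds for approximate LDCs.
In \emph{Proc. ICALP}, 2014.

\bibitem[BDWY11]{BDWY11}
B.~Barak, Z.~Dvir, A.~Wigderson, and A.~Yehudayoff.
Rank bounds for design matrices with applications to combinatorial geometry and locally correctable codes.
In \emph{Proc. STOC}, pages 519--528, 2011.

\bibitem[BHKL25]{BHKL25}
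A.~Basu, J.-T. Hsieh, P.~K. Kothari, and A.~D. Lin.
Improved lower bounds for all odd-query locally decodable codes.
In \emph{Proc. FOCS}, 2025.

\bibitem[DH16]{DH16}
Z.~Dvir and G.~Hu.
Sylvester-Gallai for arrangements of subspaces.
\emph{Discrete Comput. Geom.}, 56(4), 2016.

\bibitem[DS07]{DS07}
Z.~Dvir and A.~Shpilka.
Locally decodable codes with two queries and polynomial identity testing for depth 3 circuits.
\emph{SIAM J. Comput.}, 36(5):1404--1434, 2007.

\bibitem[DSW14]{DSW14}
Z.~Dvir, S.~Saraf, and A.~Wigderson.
Improved rank bounds for design matrices and a new proof of Kelly's theorem.
\emph{Forum Math. Sigma}, 2:e4, 2014.

\bibitem[DSW17]{DSW17}
Z.~Dvir, S.~Saraf, and A.~Wigderson.
Superquadratic lower bound for 3-query locally correctable codes over the reals.
\emph{Theory of Computing}, 13, 2017.

\bibitem[Efr12]{Efr12}
K.~Efremenko.
3-query locally decodable codes of subexponential length.
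\emph{SIAM J. Comput.}, 41(6):1694--1703, 2012.

\bibitem[For02]{For02}
J.~Forster.
A linear lower bound on the unbounded error probabilistic communication complexity.
\emph{J. Comput. System Sci.}, 65(4):612--625, 2002.

\bibitem[GKST06]{GKST06}
O.~Goldreich, H.~Karloff, L.~J. Schulman, and L.~Trevisan.
Lower bounds for linear locally decodable codes and private information retrieval.
\emph{Comput. Complexity}, 15(3):263--296, 2006.

\bibitem[JM25]{JM25}
O.~Janzer and P.~Manohar.
A $k^{q/(q-2)}$ lower bound for odd query locally decodable codes from bipartite Kikuchi graphs.
In \emph{Proc. FOCS}, 2025.

\bibitem[KM24]{KM24}
P.~K. Kothari and P.~Manohar.
An exponential lower bound for linear 3-query locally correctable codes.
In \emph{Proc. STOC}, 2024.

\bibitem[KT00]{KT00}
J.~Katz and L.~Trevisan.
On the efficiency of local decoding procedures for error-correcting codes.
In \emph{Proc. STOC}, pages 80--86, 2000.

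\bibitem[KW04]{KW04}
I.~Kerenidis and R.~de~Wolf.
Exponential lower bound for 2-query locally decodable codes via a quantum argument.
\emph{J. Comput. System Sci.}, 69(3):395--420, 2004.

\bibitem[Woo12]{Woo12}
D.~P. Woodruff.
A quadratic lower bound for three-query linear locally decodable codes over any field.
\emph{J. Comput. Sci. Tech.}, 27(4):678--686, 2012.

\bibitem[Yek08]{Yek08}
S.~Yekhanin.
Towards 3-query locally decodable codes of subexponential length.
\emph{J. ACM}, 55(1), 2008.

\end{thebibliography}

\end{document}
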